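\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\calA}{\mathcal A}
\newcommand{\calV}{\mathcal V}
\newcommand{\ep}{\varepsilon}
\newcommand{\T}{\Theta}
\newcommand{\op}{\operatorname}
\newcommand{\tr}{\op{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Theta series and the exact constant in the reverse Minkowski theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use a variational problem attached to the theta series of a lattice and of its dual to show that, in every dimension and for every $\ep\le1$, the lattice $\ZZ^n$ has the largest smoothing parameter $\eta_\ep$ among stable lattices. This determines the exact constant in the reverse Minkowski theorem.
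\end{abstract}
\maketitle

\section*{Introduction}
By Minkowski's theorem, a lattice with a sublattice of small determinant has many short vectors. Dadush conjectured a converse, which was studied in \cite{DR} and proved by Regev and Stephens-Davidowitz \cite{RSD24}. For a lattice $L$ of rank $n$ and $s>0$ put
$$\T_L(s):=\sum_{y\in L}e^{-s|y|^2},\qquad \vartheta(s):=\T_\ZZ(s),$$
and call $L$ \emph{weakly stable} if all its non-zero sublattices have determinant at least one. The reverse Minkowski theorem states that for such a lattice $\T_L(s)\le 3/2$ when $s\ge100\pi(\log n+2)^2$.

The example of $\ZZ^n$ shows that one cannot go below the solution of $\vartheta(s)^n=3/2$. Regev and Stephens-Davidowitz asked whether this example is extremal, and more generally whether $\T_L(s)\le\vartheta(s)^n$ for all $s$. They proved this for $s\ge(n+2)/2$ and for $s\le 2\pi^2/(n+2)$, by showing that the theta series then has no local maxima on the space of stable lattices. The threshold in the reverse Minkowski theorem is only of order $\log n$, and local maxima do exist in general \cite{HMTVZ}.

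Since then the analogous inequality has been proved for the Epstein zeta function in its range of convergence \cite{ERSD}. Letwin, Reis and Rothvoss \cite{LRR} found a new proof of the reverse Minkowski theorem, in which weak stability is characterized up to a universal dilation. The exact inequality is known for integral unimodular lattices of rank at most $32$ \cite{Kom1}, for lattices obtained from binary self-dual codes \cite{Kom2}, and for extremal unimodular lattices \cite{SDS}.

Our main result gives the exact threshold, for all lattices and in all dimensions. Recall from \cite{MR} that the smoothing parameter $\eta_\ep(L^*)$ of the dual lattice is the number $\eta>0$ with $\T_L(\pi\eta^2)=1+\ep$.

\begin{thm}\label{thm:exact}
Let $L$ be a weakly stable lattice of rank $n$, and let $s>0$ satisfy $\vartheta(s)^n\le2$. Then
$$\T_L(s)\le\vartheta(s)^n,$$
with equality only if $L$ is isometric to $\ZZ^n$. Consequently, for every lattice $L$ of rank $n$ and every $0<\ep\le1$,
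$$\eta_\ep(L^*)\le\eta_\ep(\ZZ^n)\cdot\max_{0\ne M\subset L}(\det M)^{-1/\op{rk}M},$$
and the constant $\eta_\ep(\ZZ^n)$ is optimal.
\end{thm}

We do not prove the exact inequality when $\vartheta(s)^n>2$, so the question of \cite{RSD24} for all $s$ is not settled here. The proof of Theorem \ref{thm:exact} does, however, pass through the following estimate, which is valid at every scale.

\begin{thm}\label{thm:all}
Let $L$ be a weakly stable lattice of rank $n$. Then
$$\T_L(s)^{1/n}\le1+\frac{e^{\pi-s}}{4\pi-1}\qquad\text{for } s\ge\pi,$$
and $\T_L(s)^{1/n}-1\le1.00035\,(\vartheta(s)-1)$ for all $s>0$.
\end{thm}

Our tool is a theta series in which $y\in L$ and $w\in L^*$ are coupled by the factor $e^{2ix\,y\cdot w}$. Since $y\cdot w$ is an integer, this series is periodic in the single real variable $x$. From it we build a periodic function of $x$ whose second derivative is bounded above, thanks to Riemann's bilinear relation. Its behaviour near $x=0$ then bounds the rate of decay of $\T_L$ from below.

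In section 1 we fix notation and recall what we need on stable lattices. Section 2 contains an inequality for fourth cumulants, which we apply in section 3 to a variational problem. We prove Theorem \ref{thm:all} in section 4, and Theorem \ref{thm:exact} in section 5.

\section{Definitions and notation}
Inequalities between symmetric matrices refer to the positive semidefinite order, and $|H|^2:=\tr(HH^t)$. The dot product is extended bilinearly to complex vectors. For a lattice $L\subset\RR^n$ of rank $n$ and a matrix $Q>0$ we write $\T_L(Q):=\sum_{y\in L}e^{-y\cdot Qy}$, so that $\T_L(s)=\T_L(sI)$.

\subsection{Stable lattices}
A lattice is \emph{stable} if it is weakly stable and has determinant one. For a primitive sublattice $M\subset L$ we identify $L/M$ with the projection of $L$ to $M^\perp$. The following facts are standard, see \cite{Gr} and \cite[\S2]{RSD24}.

\begin{enumerate}
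\item[(a)] The stable lattices of rank $n$ form a compact set, closed under duality. If $L$ is stable and $0\neq M\ne L$ is primitive of determinant one, then $M$ and $L/M$ are stable. If there is no such $M$, then all lattices of determinant one close to $L$ are stable.
\item[(b)] Every lattice has a canonical filtration by primitive sublattices, whose successive quotients have the form $\sqrt{\mu_j}\,L_j$ with $L_j$ stable and $\mu_1<\mu_2<\cdots$. The lattice is weakly stable if and only if $\mu_1\ge1$.
\item[(c)] We have $\T_L(s)\le\T_M(s)\T_{L/M}(s)$, with equality only if $L$ is the orthogonal sum of $M$ and $L/M$. Indeed, by Poisson summation a non-trivial coset of $M$ in its span has smaller Gaussian mass than $M$.
\end{enumerate}

By (b) and (c), it is enough to prove both theorems for stable lattices. These facts also let us pass from scalars to matrices.

\begin{lm}\label{lm:major}
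Let $\varphi$ be a positive function on $[s_0,\infty)$ such that $\log\varphi$ is a convex function of $\log s$. Suppose that $\T_{L'}(s)\le\varphi(s)^{\op{rk}L'}$ for all $s\ge s_0$ and all stable $L'$ of rank at most $n$. Then $\T_L(Q)\le\det\varphi(Q)$ for every stable $L$ of rank $n$ and every $Q\ge s_0I$.
\end{lm}
\begin{proof}
Let $q_1\le\dots\le q_n$ be the eigenvalues of $Q$. Let $\nu_1\le\dots\le\nu_n$ be the numbers $\mu_j$ of the lattice $Q^{1/2}L$, each repeated $\op{rk}L_j$ times. A sublattice of $Q^{1/2}L$ of rank $k$ has squared determinant at least $q_1\cdots q_k$. Hence
$$\log(\nu_1\cdots\nu_k)\ge\log(q_1\cdots q_k)$$
whenever $k$ is the rank of a member of the filtration, with equality for $k=0,n$. Between two such ranks the left side is linear in $k$ and the right side is convex, so the inequality holds for all $k$. Thus $(\log\nu_i)$ is majorized by $(\log q_i)$. By (c) and Karamata's inequality, $\T_L(Q)\le\prod\varphi(\nu_i)\le\prod\varphi(q_i)$.
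\end{proof}

\subsection{Discrete Gaussians}
A \emph{centered discrete Gaussian} is a random point of a lattice whose law is proportional to $e^{-y\cdot Qy}$ for some $Q>0$. For $Q=sI$ we denote its covariance matrix by $C_L(s)$, and set
$$c_L(s):=\frac1n\tr C_L(s)=-\frac1n\,\frac{d}{ds}\log\T_L(s).$$
If $\det L=1$, Poisson summation and its derivative give
\begin{equation}\label{poisson}
\T_L(s)=\Big(\frac\pi s\Big)^{n/2}\T_{L^*}\Big(\frac{\pi^2}s\Big),\qquad
s\,c_L(s)+\frac{\pi^2}{s}\,c_{L^*}\Big(\frac{\pi^2}s\Big)=\frac12 .
\end{equation}

The characteristic function $\chi(\xi):=\EE e^{i\xi\cdot y}$ is, again by Poisson summation, the normalized Gaussian mass of a coset of the dual lattice. In particular it is positive. The main inequality of \cite{RSD17} reads
$\chi(\xi+\zeta)\chi(\xi-\zeta)\ge\chi(\xi)^2\chi(\zeta)^2$.
Letting $\zeta\to0$, as is done there, one gets
\begin{equation}\label{hessian}
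-\nabla^2\log\chi(\xi)\le C_L(s)\qquad\text{for all }\xi\in\RR^n.
\end{equation}

\section{Fourth cumulants of theta series}
Let $X$ be a symmetric random vector with covariance matrix $C$ and fourth cumulants $\kappa_{ijkl}$. For quadratic forms $q=X\cdot HX$ and $q'=X\cdot H'X$, with $H,H'$ symmetric, put $\kappa(q,q'):=\sum\kappa_{ijkl}H_{ij}H'_{kl}$. Then
\begin{equation}\label{wick}
\op{Cov}(q,q')=\kappa(q,q')+2\tr(HCH'C).
\end{equation}
The following lemma rests on Riemann's bilinear relation, used in the same way as in \cite{RSD17} and in Ginibre's method of duplicated variables \cite{Gi}.

\begin{lm}\label{lm:cumulant}
Let $X$ be a centered discrete Gaussian, and let $\alpha,\beta\in\RR^n$ be linear functions of $X$. Then
$$\kappa(\alpha\cdot\beta,\alpha\cdot\beta)\le\kappa(\alpha\cdot\alpha,\beta\cdot\beta).$$
\end{lm}
\begin{proof}
Let $\Lambda$ be the lattice, let $X'$ be an independent copy of $X$, and put $X_\pm:=X\pm X'$. The pair $(X_+,X_-)$ runs over the pairs of points of $\Lambda$ congruent modulo $2\Lambda$, and its weight factors by the parallelogram law. Given their common class, $X_+$ and $X_-$ are therefore independent and identically distributed. Hence $\op{Cov}(q(X_+),q(X_-))\ge0$ for every quadratic form $q$. On the other hand,
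$$q(X_+)+q(X_-)=2q(X)+2q(X'),\qquad q(X_+)-q(X_-)=4X\cdot HX',$$
so this covariance equals $2\op{Var}q-4\tr(HCHC)=2\kappa(q,q)$. Thus $\kappa(q,q)\ge0$.

Since the tensor $\kappa_{ijkl}$ is symmetric, the difference of the two sides in the lemma is $\sum_{i<j}\kappa(q_{ij},q_{ij})$, where $q_{ij}:=\alpha_i\beta_j-\alpha_j\beta_i$.
\end{proof}

We now fix a stable lattice $L\subset\RR^n$ and $s>0$, and write $C:=C_L(s)$. For a matrix $R>0$ and $x\in\RR$ define
$$Z(R,x):=\sum_{y\in L,\ w\in L^*}\exp\big(-s|y|^2-w\cdot Rw+2ix\,y\cdot w\big).$$
This function has period $\pi$ in $x$. Poisson summation in $w$ gives
\begin{equation}\label{real}
Z(R,x)=\frac{\pi^{n/2}}{\sqrt{\det R}}\sum_{y,y'\in L}\exp\big(-s|y|^2-z\cdot R^{-1}z\big),\qquad z:=\pi y'-xy .
\end{equation}
We put $u:=\log Z$ and $v:=iw$. We write $\av{\,\cdot\,}$ for the average with respect to the complex weights
$$Z^{-1}\exp\big(-s|y|^2+v\cdot Rv+2x\,y\cdot v\big).$$
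By Poisson summation, the marginals of $y$ and of $w$ are both probability measures. Keeping only $w=0$, and using the triangle inequality, we get
\begin{equation}\label{Zbounds}
\T_L(s)\le Z(R,x)\le Z(R,0)=\T_L(s)\T_{L^*}(R).
\end{equation}
Moreover $\nabla_Ru=\av{vv^t}\le0$.

Replacing $xy$ by $xy+b/2$ in \eqref{real}, we find for real vectors $a,b$
$$\av{e^{a\cdot y+b\cdot v}}=e^{-b\cdot R^{-1}b/4}\;\EE\, e^{a\cdot y+b\cdot R^{-1}z},$$
where $\EE$ refers to the centered discrete Gaussian on $L\oplus L$ appearing in \eqref{real}. So the moments of $(y,v)$ are real, and its fourth cumulants are those of $(y,R^{-1}z)$. It follows that \eqref{wick} and Lemma \ref{lm:cumulant} hold for real linear functions of $(y,v)$, with all averages taken in the sense of $\av{\,\cdot\,}$.

\section{A variational problem}
Consider piecewise smooth paths $R(r)$, $0\le r\le T$, of symmetric matrices with $R(0)=R_0>0$ and $\dot R>0$. We define the action
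$$\calA(R,x):=\int_0^T\big(\log\det\dot R+u(R,x)\big)\,dr-\tr R(T).$$
We call a path an \emph{extremal} if it satisfies the Euler--Lagrange equations
\begin{equation}\label{EL}
\dot R=A^{-1},\qquad \dot A=\av{vv^t},\qquad R(0)=R_0,\qquad A(T)=I .
\end{equation}
Along an extremal $A\ge I$, so that $\dot R\le I$. Differentiation also shows that $\log\det\dot R+u(R,x)$ is constant.

\begin{lm}\label{lm:second}
Let $R$ be an extremal, let $U(r)$ be a smooth path of symmetric matrices with $U(0)=0$, and let $\delta\in\RR$. Then
$$\calA'':=\frac{d^2}{dt^2}\Big|_{t=0}\calA(R+tU,x+t\delta)\le4\delta^2\tr C .$$
If $\delta=0$, equality holds only for $U=0$.
\end{lm}
\begin{proof}
Put $a:=2\delta y+Uv$, $N:=\av{av^t}$ and $F(r):=\av{a\cdot Aa}$. We have
$$\calA''=\int_0^T\big(\op{Var}(a\cdot v)-\tr(A\dot UA\dot U)\big)\,dr .$$
By \eqref{wick},
$$\op{Var}(a\cdot v)=\kappa(a\cdot v,a\cdot v)+\tr\big(\av{aa^t}\av{vv^t}\big)+\tr (N^2).$$
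To differentiate $F$ we must differentiate $A$, $a$ and the weights. The weights contribute $\op{Cov}(a\cdot Aa,\,v\cdot\dot Rv)$. Using \eqref{EL} and \eqref{wick} we obtain
\begin{align*}
\dot F={}&\tr\big(\av{aa^t}\av{vv^t}\big)+2\tr(\dot UAN)\\
&+\kappa(a\cdot Aa,\,v\cdot A^{-1}v)+2\tr(ANA^{-1}N^t).
\end{align*}
Apply Lemma \ref{lm:cumulant} with $\alpha=A^{1/2}a$ and $\beta=A^{-1/2}v$. With $W:=A^{1/2}\dot UA^{1/2}$ and $B:=A^{1/2}NA^{-1/2}$, the integrand of $\calA''$ is then at most
$$\dot F-|W|^2-2\tr(WB)-2|B|^2+\tr(B^2)\le\dot F-|W+B|^2 .$$
Therefore
$$\calA''\le F(T)-F(0)-\int_0^T|W+B|^2dr .$$

Here $F(0)=4\delta^2\av{y\cdot Ay}\ge0$. To bound $F(T)=\av{a\cdot a}$ we condition on $w$. The conditional mean of $y$ is $-i\nabla\log\chi$ and its conditional covariance is $-\nabla^2\log\chi$, both evaluated at $2xw$. So the conditional average of $a\cdot a$ is
$$-4\delta^2\tr\nabla^2\log\chi-|Uw-2\delta\nabla\log\chi|^2 .$$
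By \eqref{hessian} this is at most $4\delta^2\tr C$. As the marginal of $w$ is a probability measure, the inequality of the lemma follows.

If $\delta=0$ and $\calA''=0$, then $W+B=0$. This is the linear differential equation $\dot U=-U\av{vv^t}A^{-1}$, and hence $U=0$.
\end{proof}

\begin{prop}\label{prop:value}
For all $R_0>0$, $T\ge0$ and $x\in\RR$ there is exactly one extremal, and it maximizes the action. Its action $\calV(R_0,T,x)$ satisfies
\begin{equation}\label{semiconcave}
\calV(R_0,T,0)-\calV(R_0,T,x)\le2x(\pi-x)\tr C\qquad(0\le x\le\pi).
\end{equation}
\end{prop}
\begin{proof}
We regard $A(T)=I$ as an equation for the initial value $A(0)$. An element of the kernel of its linearization gives a solution $(U,\tilde A)$ of the linearization of \eqref{EL}, with $\tilde A=-A\dot UA$, $U(0)=0$ and $\tilde A(T)=0$. For this $U$ and $\delta=0$,
$$\calA''=\int_0^T\frac d{dr}\tr(\tilde AU)\,dr=0 .$$
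By Lemma \ref{lm:second} we get $U=0$, so the kernel is trivial. Thus every extremal continues smoothly and locally uniquely in the parameters $(R_0,T,x)$.

Every extremal satisfies $R_0\le R\le R_0+TI$ and $A\ge I$. For parameters in a compact set $\dot A$ is therefore bounded, and the extremals form a compact set. Their number is thus locally constant. It is one for $T=0$, hence it is always one, and $\calV$ is smooth.

Maximality is the classical Hamilton--Jacobi argument. The first variation gives $\nabla_{R_0}\calV=-A(0)$. A final segment of an extremal is an extremal, and this gives $\partial_T\calV=u(R_0,x)-\log\det A(0)-n$. For any admissible path $P$, writing $A=-\nabla\calV(P(r),T-r,x)$, we then have
\begin{align*}
\frac d{dr}\calV(P(r),T-r,x)&=-\tr(A\dot P)+\log\det A+n-u(P,x)\\
&\le-\log\det\dot P-u(P,x).
\end{align*}
Since $\calV(P(T),0,x)=-\tr P(T)$, integration yields $\calA(P,x)\le\calV(R_0,T,x)$.

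Finally, the first variation vanishes at an extremal, so $\partial_x^2\calV$ equals $\calA''$ for $U=\partial_xR$ and $\delta=1$. By Lemma \ref{lm:second}, the function $\calV+2x(\pi-x)\tr C$ is concave in $x$. By periodicity it takes the same value at $0$ and at $\pi$, which gives \eqref{semiconcave}.
\end{proof}

\section{The rate of decay of the theta series}
We now estimate the left side of \eqref{semiconcave} from below for small $x$.

\begin{prop}\label{prop:rate}
Let $L$ be stable of rank $n$, let $s>0$, and put $f:=\T_L(s)^{1/n}$. Let $\psi$ be a positive non-increasing $C^1$ function on $[0,\infty)$ with $\psi(0)=f$, such that $\T_L(sI+P)\le\det\psi(P)$ for all $P\ge0$. Then
$$c_L(s)\ge\frac{J}{\sqrt\pi\,f},\qquad\text{where}\quad J:=\int_0^\infty\big(f-\psi(\nu^{-2})\big)\,d\nu .$$
\end{prop}
\begin{proof}
We let $x\to0^+$, with $L,s,\psi$ fixed. Put $\rho:=x^3$ and $r_1:=x^{1/(n+1)}$. Let $R$ be the extremal for $(\rho I,T,x)$, and let $E$ be the constant value of $(Z(R,x)\det\dot R)^{1/n}$. Since $\dot R(T)=I$, we have $E^n=Z(R(T),x)\ge f^n$.

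By \eqref{Zbounds}, $\det\dot R\ge1/\T_{L^*}(\rho)$. Together with $\dot R\le I$, this bounds $\dot R$ from below independently of $T$. Hence $E\to f$ as $T\to\infty$, and we choose $T=T(x)\ge1$ so that $E=f+o(1)$.

For $r\le r_1$ we have $R\le2r_1I$. Consider a term of \eqref{real} with $y'\ne0$. If $x|y|\le\pi|y'|/2$, then $z\cdot R^{-1}z\ge|y'|^2/r_1$. Otherwise $s|y|^2/2\ge|y'|^2/r_1$, once $x$ is small. The sum of these terms is thus at most $\T_L(s/2)(\T_L(1/r_1)-1)=o(x)$. The terms with $y'=0$ add up to $\T_L(sI+x^2R^{-1})\ge1$. Uniformly on $[0,r_1]$ we obtain
\begin{equation}\label{energy}
E^n\le(1+o(x))\,\pi^{n/2}\,\frac{\det\dot R}{\sqrt{\det R}}\,\det\psi(x^2R^{-1}).
\end{equation}

The arithmetic-geometric mean inequality gives $\frac d{dr}(\det R)^{1/n}\ge(\det\dot R)^{1/n}$. By \eqref{energy}, the derivative of $(\det R)^{1/2n}$ is then bounded below by a positive constant. So $\det R(r_1)$ is at least a constant times $r_1^{2n}$. Since $R(r_1)\le2r_1I$, its eigenvalues $\ell_1,\dots,\ell_n$ are all at least a constant times $r_1^{n+1}=x$. Therefore
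$$d_i:=\int_\rho^{\ell_i}\frac{f-\psi(x^2/\lambda)}{\sqrt\lambda}\,d\lambda
=2x\int_{\sqrt\rho/x}^{\sqrt{\ell_i}/x}\big(f-\psi(\nu^{-2})\big)d\nu=2Jx+o(x).$$

The path $R$ is real analytic, so it has analytic eigenvalues $\lambda_i(r)$ and orthonormal eigenvectors. The $\dot\lambda_i$ are the diagonal entries of $\dot R$ in this basis, and Hadamard's inequality gives $\det\dot R\le\prod\dot\lambda_i$. Put $b_i:=2(\sqrt{\ell_i}-\sqrt\rho)$ and $b:=(\prod b_i)^{1/n}$. We take $n$-th roots in \eqref{energy}, integrate over $[0,r_1]$ and apply H\"older's inequality:
$$r_1E\le(1+o(x))\sqrt\pi\,\prod_i(fb_i-d_i)^{1/n}.$$
The geometric mean is superadditive, so the product is at most $fb-\prod d_i^{1/n}$. Hence
\begin{equation}\label{gain}
\sqrt\pi\,fb\ge r_1E+2\sqrt\pi\,Jx+o(x).
\end{equation}

We now construct a competitor $P$ for the problem with $x=0$. On $[0,r_1]$ let $P^{1/2}$ move linearly from $\sqrt\rho\,I$ to $R(r_1)^{1/2}$, and on $[r_1,T]$ let $P=R$. On the first interval, \eqref{real} gives
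$$Z(P,0)\det\dot P\ge(\sqrt\pi\,fb/r_1)^n .$$
On the second, $u(P,0)\ge u(R,x)$ by \eqref{Zbounds}. Since $x/r_1\to0$, Proposition \ref{prop:value} and \eqref{gain} yield
$$2\pi x\tr C\ge\calA(P,0)-\calA(R,x)\ge nr_1\log\frac{\sqrt\pi\,fb}{r_1E}\ge\frac{2\sqrt\pi\,nJ}{f}\,x+o(x).$$
Dividing by $2\pi nx$ proves the proposition.
\end{proof}

\begin{proof}[{\bf Proof of theorem \ref{thm:all}}]
Fix a bound for the rank and a number $\frac12\le a<1$. Let $K$ be the supremum of
$$e^{as}\big(\T_L(s)^{1/\op{rk}L}-1\big)$$
over $s\ge\pi$ and over the stable lattices $L$ within this bound. Non-zero vectors of such lattices have length at least one, so the expression tends to zero uniformly as $s\to\infty$. By compactness the supremum is attained, say at $s_0$ and at a lattice $L$. Put
$$\varphi(s):=1+Ke^{-as},\qquad p(s):=1-1/\varphi(s).$$
Comparing derivatives at $s_0$ gives
\begin{equation}\label{tangent}
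c_L(s_0)\ge a\,p(s_0),\qquad\text{with equality if } s_0>\pi .
\end{equation}

By \eqref{poisson} we have $s_0c_L(s_0)\le\frac12$. For $s\ge s_0$ it follows that
$$as(1-p(s))\ge as_0(1-p(s_0))\ge\tfrac\pi2-\tfrac12>1 .$$
The derivative of $\log\varphi$ with respect to $\log s$ is $-as\,p$, and $(sp)'=p\,(1-as(1-p))<0$. So Lemma \ref{lm:major} applies, and we may use Proposition \ref{prop:rate} at $s_0$ with $\psi(t)=\varphi(s_0+t)$. Since $\int_0^\infty(1-e^{-a/\nu^2})\,d\nu=\sqrt{\pi a}$, the result is
\begin{equation}\label{rate}
c_L(s_0)\ge\sqrt a\,p(s_0).
\end{equation}

As $\sqrt a>a$, \eqref{tangent} forces $s_0=\pi$. By \eqref{poisson} the supremum is then attained at $L^*$ as well, and one of $c_L(\pi)$, $c_{L^*}(\pi)$ is at most $1/4\pi$. Applying \eqref{rate} to that lattice gives $p(\pi)\le1/(4\pi\sqrt a)$, that is,
$$K\le\frac{e^{a\pi}}{4\pi\sqrt a-1}.$$
Letting $a\to1$ proves the first assertion.

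Since $e^\pi/(4\pi-1)<2.0007$ and $\vartheta(s)-1\ge2e^{-s}$, the second assertion follows for $s\ge\pi$. It can be written as
$$\T_L(s)^{1/n}/\vartheta(s)\le1+0.00035\,\big(1-1/\vartheta(s)\big).$$
For stable $L$ the left side is unchanged under $(L,s)\mapsto(L^*,\pi^2/s)$, and the right side is decreasing in $s$. So the assertion also holds for $s<\pi$.
\end{proof}

\begin{rem}
For $L=\ZZ$ and $\psi(t)=\vartheta(s+t)$, Proposition \ref{prop:rate} reads $\sum k^2e^{-sk^2}\ge\sum|k|e^{-sk^2}$. The loss in Theorem \ref{thm:all} thus comes from the integers $k$ with $|k|\ge2$.
\end{rem}

\section{Local maxima of small mass}
To remove this loss we follow the scheme of \cite{SW,RSD24}: a maximum on the boundary of the set of stable lattices is treated by induction, and it remains to study local maxima. We first collect what the local maximum condition implies. The last part of the next lemma refines the classical use of the Cauchy--Binet formula for isotropic measures.

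\begin{lm}\label{lm:local}
Let $n\ge2$, and let $L$ be a local maximum of $\T_L(s)$ among lattices of rank $n$ and determinant one. Let $\lambda$ be the least squared length of a non-zero vector of $L$, and put
$$m:=-\frac d{ds}\log\big(\T_L(s)-1\big),\qquad \zeta:=s\lambda^2 .$$
Then
\begin{gather}
n+2\ge2sm,\label{loc1}\\
e^{s\lambda}\ge\frac{2(n-1)\,\zeta}{m\,(\T_L(s)-1)},\label{loc2}\\
m\left(\frac{n+1}{2n}+\frac{n-1}{2n}\cdot\frac m\zeta\right)\ge1.\label{loc3}
\end{gather}
\end{lm}
\begin{proof}
Let $y$ be the discrete Gaussian on $L$ with parameter $s$, conditioned to be non-zero. Then $\EE|y|^2=m$. For a traceless symmetric matrix $H$, the first two derivatives of $\T_L(se^{tH})$ at $t=0$ give
\begin{equation}\label{critical}
\EE\,yy^t=\frac mn\,I,\qquad \EE(y\cdot Hy)^2\le\frac m{ns}\,|H|^2 .
\end{equation}
Summing over an orthonormal basis of traceless symmetric matrices gives $\EE|y|^4\le m(n+2)/2s$. Since $\EE|y|^4\ge m^2$, this implies \eqref{loc1}.

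For \eqref{loc2}, take $H=ee^t-I/n$, where $e$ is the unit vector along a shortest vector. On the left side of the inequality in \eqref{critical} keep only this vector and its opposite.

Now let $V$ be a subspace of codimension $k\ge1$, let $\Pi$ be the projection to $V^\perp$, and put $\alpha:=k/n$. By \eqref{critical}, the variable $y\cdot(\Pi-\alpha I)y$ has mean zero and variance at most $m\alpha(1-\alpha)/s$. It is at most $-\alpha\lambda$ when $y\in V$. Cantelli's inequality therefore gives
$$\op{Prob}(y\notin V)\ge\frac{\alpha}{\alpha+(1-\alpha)m/\zeta}.$$
Take independent copies $y_1,\dots,y_n$ of $y$. Their determinant is an integer, so its mean square is at least the probability that they are linearly independent. By Cauchy--Binet this mean square is $n!\,(m/n)^n$. Thus
$$m^n\prod_{k=1}^n\frac kn\ge\prod_{k=1}^n\frac{k/n}{k/n+(1-k/n)\,m/\zeta}.$$
Cancelling the numerators and applying the arithmetic-geometric mean inequality to the denominators, we get \eqref{loc3}.
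\end{proof}

\begin{proof}[{\bf Proof of theorem \ref{thm:exact}}]
We may assume that $L$ is stable. If $s<\pi$, then $\vartheta(\pi^2/s)^n\le\vartheta(s)^n\le2$, so by \eqref{poisson} we may also assume that $s\ge\pi$. We use induction on $n$, the case $n=1$ being trivial.

Let $L$ maximize $\T_L(s)$ among stable lattices of rank $n\ge2$, so that $\T_L(s)\ge\vartheta(s)^n$. If $L$ has a proper non-zero primitive sublattice of determinant one, then (a), (c) and the induction hypothesis show that $L$ is isometric to $\ZZ^n$. Otherwise $L$ is a local maximum as in Lemma \ref{lm:local}, and we derive a contradiction. Since $m\ge\lambda\ge1$, \eqref{loc1} gives $n\ge5$.

We first bound $m$. Put $g:=\vartheta(s)-1<0.0865$, $s':=s-0.025$ and $g':=e^{0.0255}g$. Since $s'>3.1$, we have $\vartheta(s')-1\le2.0002\,e^{-s'}$. Theorem \ref{thm:all} then gives $\T_L(s')\le(1+g')^n$. The function $\log(\T_L-1)$ is convex in $s$, and so
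$$m\le40\log\frac{(1+g')^n-1}{(1+g)^n-1}.$$
The derivative of $\log((1+t)^n-1)$ with respect to $\log t$ is
$$D_n(t):=\frac{nt\,(1+t)^{n-1}}{(1+t)^n-1}=\frac{n}{\sum_{j=0}^{n-1}(1+t)^{-j}},$$
which increases with $t$ and with $n$. Hence $m\le1.02\,D_n(g')$.

For $n\le8$ we have $D_n(g')\le D_8(0.089)<1.323$. For all $n$, the number $G:=(1+g')^n$ is at most $2^{1.026}<2.04$, and $D_n(g')\le G\log G/(G-1)<1.399$. We conclude that
$$m<1.35\quad(5\le n\le8),\qquad m<1.43\quad(n\ge9).$$

Next we bound $\zeta$. Theorem \ref{thm:all} gives $\T_L(s)\le2^{1.00035}<2.001$ and $\log\T_L(s)\le2.0007\,ne^{-s}$. Therefore
$$\T_L(s)-1\le\frac{1.001}{\log2.001}\,\log\T_L(s)\le2.89\,ne^{-s}.$$
With the bounds on $m$, inequality \eqref{loc2} becomes $e^{s(\lambda-1)}\ge\beta\zeta$, where $\beta=0.41$ for $5\le n\le8$ and $\beta=0.43$ for $n\ge9$.

We have $\zeta\ge s\ge\pi$. If $\zeta\le4.6$, then $s(\lambda-1)=\sqrt{s\zeta}-s\le\sqrt{\pi\zeta}-\pi$, and hence
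$$\sqrt{\pi\zeta}-\pi-\log(\beta\zeta)\ge0 .$$
The left side increases with $\zeta\ge\pi$. It is less than $-0.03$ at $(\beta,\zeta)=(0.41,\,4.3)$, and less than $-0.02$ at $(0.43,\,4.6)$. Thus
$$\zeta>4.3\quad(5\le n\le8),\qquad \zeta>4.6\quad(n\ge9).$$

Since $m<\zeta$, the left side of \eqref{loc3} decreases with $n$. In the two cases it is at most
$$1.35\Big(\frac35+\frac25\cdot\frac{1.35}{4.3}\Big)<0.98
\qquad\text{and}\qquad
1.43\Big(\frac59+\frac49\cdot\frac{1.43}{4.6}\Big)<0.993 .$$
This contradicts \eqref{loc3}, and proves the inequality together with its equality case.

For the statement on smoothing parameters, rescale $L$ so that the maximum over $M$ equals one. Then $L$ is weakly stable, and we apply the inequality with $s=\pi\eta_\ep(\ZZ^n)^2$, for which $\vartheta(s)^n=1+\ep\le2$. Equality holds for $L=\ZZ^n$.
\end{proof}

\end{document}
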